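\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Square functions and cone multipliers\\
for symmetric cones of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the cone multiplier problem for every irreducible symmetric
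cone $\Omega$. If $\Omega$ has dimension $n$, rank $r\ge2$ and
determinant $\Delta$, and if $\lambda>0$, then
$(\Delta(\xi)/(\tr\xi)^r)^\lambda\one_\Omega$ is a Fourier multiplier
of $L^p$, $1<p<\infty$, exactly when
$\lambda>(\frac{2n}r-1)|\frac1p-\frac12|-\frac12$. We also prove the
direct and reverse square function inequalities for the Whitney
decomposition of $\Omega$, with logarithmic loss, in the optimal range
$\frac{2n-r}{n}\le p\le\frac{2n-r}{n-r}$. This is also the range in
which the Cauchy--Szeg\H{o} projector is locally bounded with an
arbitrarily small loss of derivatives. The results extend to all ranks
the recent theorems for light-cones. They follow from a multiplier
theorem for cones defined by a linear matrix inequality, whose exponent
depends only on the size of the matrices.
\end{abstract}

\section{Introduction}

Fix a simple Euclidean Jordan algebra $V$, of dimension $n$ and rank
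$r\ge2$, and call $\Omega$ its symmetric cone. Our notation is that of
\cite{FK}: $\be$ is the unit, $\Delta$ the determinant, and
$(x|y)=\tr(xy)$ the inner product. All the results below are governed by
the two numbers
\[
N=\frac{2n}r-1,\qquad p_\Omega=\frac{2N}{N-1}=\frac{2n-r}{n-r}.
\]
For the light-cone in $\R^n$ one has $r=2$ and $N=n-1$. For the cone of
positive definite real matrices of order $r$ one has $n=r(r+1)/2$,
whereas $N=r$.

B\'ekoll\'e, Bonami, Garrig\'os and Ricci \cite{BBGR} attached to
$\Omega$ a Littlewood--Paley decomposition. Let $d$ be the invariant
Riemannian distance, and choose points $\xi_j$ for which the balls
$B_{1/2}(\xi_j)$ are disjoint and the balls $B_1(\xi_j)$ cover $\Omega$.
Let $\widehat\psi_j\in C_c^\infty(B_2(\xi_j))$ be the partition of unity
of \cite[\S3.1]{BBGR}. That paper develops the Besov spaces built on the
pieces $f*\psi_j$ and applies them to Bergman projectors. It also points
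to the square function inequality for these pieces, and to the cone
multiplier problem, as the questions in Fourier analysis which lie behind
the subject. We answer both questions in every rank.

The first theorem concerns the square function. Put
$J_\rho=\{j: d(\xi_j,\be)\le\rho\}$. The cardinality of $J_\rho$ is
exponential in $\rho$, so a power of $\rho$ is a logarithmic loss.

\begin{theorem}\label{thSF}
There is a constant $C$ such that, for $p_\Omega'\le p\le p_\Omega$ and
$\rho\ge2$,
\begin{align}
\Big\|\Big(\sum_{j\in J_\rho}|f*\psi_j|^2\Big)^{1/2}\Big\|_p
&\le C\rho^C\|f\|_p,\label{dir}\\
\Big\|\sum_{j\in J_\rho}f_j\Big\|_p
&\le C\rho^C\Big\|\Big(\sum_{j\in J_\rho}|f_j|^2\Big)^{1/2}\Big\|_p
\label{rev}
\end{align}
whenever $f,f_j\in L^p(V)$ and $f_j$ has spectrum in $B_2(\xi_j)$. The
best constant in \eqref{dir} grows exponentially with $\rho$ if
$1<p<p_\Omega'$, and so does the best constant in \eqref{rev} if
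$p_\Omega<p<\infty$.
\end{theorem}

For $p\ne2$ some loss is unavoidable in this pair of inequalities,
because $\one_\Omega$ is not a multiplier of $L^p$ \cite{F,BG}. The
second theorem tells how much $\one_\Omega$ must be smoothed. We write
$M_p$ for the space of Fourier multipliers of $L^p$.

\begin{theorem}\label{thCM}
Let $1<p<\infty$ and $\lambda>0$. Each of the three functions
\[
\Delta(\xi)^\lambda e^{-\tr\xi}\,\one_\Omega(\xi),\qquad
\Big(\frac{\Delta(\xi)}{(\tr\xi)^r}\Big)^{\lambda}\one_\Omega(\xi),\qquad
\Delta(\be-\xi^2)^\lambda\,\one_\Omega(\be-\xi^2)
\]
belongs to $M_p(V)$ if and only if
\begin{equation}\label{index}
\lambda>N\Big|\frac1p-\frac12\Big|-\frac12 .
\end{equation}
\end{theorem}

The second function is the classical cone multiplier when $r=2$. The
third one defines the Bochner--Riesz means for the unit ball of the
operator norm, when $V$ is a space of symmetric or Hermitian matrices.

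The multiplier $\one_\Omega$ itself gives the Cauchy--Szeg\H{o} projector
$\cS$ of the tube $V+i\Omega$. Ballesta Yag\"ue and Garrig\'os \cite{BG}
showed that $\cS$ is not even locally bounded on $L^p$ for $p\neq2$. In
terms of the Sobolev spaces $L^p_\eps$ we obtain the following
counterpart.

\begin{corollary}\label{corS}
Let $1<p<\infty$. Then $\cS$ maps $L^p_{\eps,\rm comp}(V)$ continuously
into $L^p_{\rm loc}(V)$ for every $\eps>0$ if and only if
$p_\Omega'\le p\le p_\Omega$.
\end{corollary}

In rank two the cone multiplier and square function problems are already
solved. After partial results of Mockenhaupt \cite{Mo}, Wolff \cite{Wo},
Bourgain and Demeter \cite{BD} and others, the cone in $\R^3$ was settled
by Guth, Wang and Zhang \cite{GWZ}. In higher dimensions, the local
smoothing conjecture was recently proved by OpenAI \cite{OAI}, and Temur
\cite{Te} deduced from that work the reverse square function estimate for
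all light-cones. For $r\ge3$ we know of no earlier result in the full
range. Two new features appear there. The smooth part of $\partial\Omega$
has only $N-1$ non-vanishing curvatures, and $\partial\Omega$ is singular
along the elements of rank at most $r-2$. Moreover $p_\Omega$ is larger
than the exponent $2(n-1)/(n-2)$ of the light-cone in $\R^n$, so no
estimate valid for all convex cones of dimension $n$ can reach it.

We derive these results from a theorem in which symmetry plays no role.
Let $\Pi_N$ be the positive definite cone in $\Sym(N)$, the space of real
symmetric matrices of order $N$. Any open convex cone $\Omega$ without
lines defines an order, $\xi\le\eta$ meaning
$\eta-\xi\in\overline\Omega$. For $\xi\in\Omega$ and $\kappa\ge1$ set
\[
[\xi]_\kappa=\{\eta:\kappa^{-1}\xi\le\eta\le\kappa\xi\},\qquad
|\eta|_\xi=\inf\{t>0:-t\xi\le\eta\le t\xi\},
\]
and for $m\in C^\infty(\Omega)$ set
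\[
\|m\|_{(L)}=\sup\{|\partial_\eta^{\,l}m(\xi)|:\ 0\le l\le L,\
\xi\in\Omega,\ |\eta|_\xi\le1\}.
\]
On the half-line these are the Mihlin norms.

\begin{theorem}\label{thM}
Let $N\ge2$ be any integer, $V$ a real vector space, and
$\cA:V\to\Sym(N)$ an injective linear map such that
$\Omega=\cA^{-1}(\Pi_N)$ is not empty. There are $C$ and $L$, depending
only on $N$, such that
\[
\|m\|_{M_p(V)}\le C(\log R)^C\|m\|_{(L)},\qquad
\Big|\frac1p-\frac12\Big|\le\frac1{2N},
\]
for all $R\ge3$, $\xi_0\in\Omega$ and $m\in C_c^\infty(\Omega)$ supported
in $[\xi_0]_R$.
\end{theorem}

The proof has two independent halves. In \S3 we majorize a function of
$L^N$ by a weight $W$ which has a plurisuperharmonic extension to
$\Sym(N)\times\C^N$. In \S4 we show that $m(D)$ is bounded on $L^2(W)$
for every such weight.

The method owes its basic ideas to \cite{OAI}, which we know through the
accounts of X.~Wang \cite{XW} and Temur \cite{Te}. These ideas are the
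Gaussian filter given by a quadratic imaginary translation, the
conservation law for the filtered wave, the use of a quaternionic
Hessian, and superharmonicity in one real and one complex time variable.
In particular, the computation in Lemma \ref{super} is the conservation
law of \cite{OAI}, written for the generic symmetric matrix. Comparing a
sum with its pieces at the radius where the Gaussian separates them is an
idea of \cite{Te}. We add two things. First, the Monge--Amp\`ere problems
on time slices are replaced by a single obstacle problem for
non-commuting vector fields. Its determinant has degree $N$, although
there are $N(N+1)/2$ physical variables. Second, the weight so obtained
serves all the Schur complements of $\xi$ at once. This permits an
induction on the rank, which takes care of the singularities of the
boundary. No theorem on light-cones is assumed.

\section{Whitney decompositions and matrix cones}

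This section collects the geometric facts that will be needed. We write
$\xi[w]=\bar w^{T}\xi w$ for $\xi\in\Sym(k)$ and $w\in\C^k$.

\subsection{Symmetric cones as sections of $\Pi_N$}

Realizations of homogeneous cones by quadratic maps are well known; see
\cite{GI}. What matters here is the size of the matrices.

\begin{lemma}\label{section}
Let $\Omega$ be an irreducible symmetric cone and $N=\frac{2n}r-1$. There
is an injective linear map $\cA:V\to\Sym(N)$ with
$\Omega=\cA^{-1}(\Pi_N)$.
\end{lemma}

\begin{proof}
We use the Peirce calculus of \cite[Ch.~IV]{FK}. Let $c$ be a primitive
idempotent and $V=V_0\oplus V_{1/2}\oplus\R c$ its Peirce decomposition.
The space $E=V_{1/2}\oplus\R c$ has dimension $N$. Let $P$ be the
quadratic representation, and let $\cA(\xi)$ be the quadratic form
$u\mapsto(\xi|P(u)c)$ on $E$. For $z\in V_{1/2}$ one computes
\begin{equation}\label{Puc}
P(z+tc)c=(z^2-\tfrac12|z|^2c)+tz+t^2c,
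\end{equation}
where the bracket lies in $V_0$ and has trace $\frac12|z|^2$. Thus
$P(u)c$ is a non-zero element of $\overline\Omega$ when $u\ne0$, and
$\cA(\Omega)\subset\Pi_N$.

If $x_0\in V_0$, then $x_0c=0$ and the multiplications by $x_0$ and $c$
commute. It follows that $P(u+x_0)c=P(u)c$. Let $c'$ be a primitive
idempotent and $u$ its component in $E$. Then
$P(u)c=P(c')c=(c'|c)c'$, with $(c'|c)\ge0$. The primitive idempotents
form a connected analytic manifold, so $(c'|c)>0$ on a dense subset of
it. Hence $\cA(\xi)\ge0$ implies $(\xi|c')\ge0$ for all $c'$, that is,
$\xi\in\overline\Omega$. This shows that $\cA$ is injective, and that the
open set $\cA^{-1}(\Pi_N)$ is contained in $\Omega$.
\end{proof}

If $\xi\in\Omega$ has eigenvalues $\lambda_i$, then
$d(\xi,\be)^2=\sum\log^2\lambda_i$. By invariance, therefore,
$B_\rho(\xi)\subset[\xi]_{e^\rho}\subset\overline B_{\sqrt r\rho}(\xi)$.

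\subsection{Lattices and partitions of unity}\label{lattices}

A family $\{\xi_j\}$ in $\Pi_k$ is \emph{separated} if
$\xi_j\notin[\xi_i]_2$ for $i\ne j$. The sets $[\xi_j]_{4/3}$ are then
disjoint and have equal invariant measure. Comparing measures we get
\begin{equation}\label{count}
\#\{j:\xi_j\in[\xi]_\kappa\}\le C\kappa^C,\qquad \xi\in\Pi_k,\ \kappa\ge1.
\end{equation}
Let $V$ be a subspace of $\Sym(k)$ and $\Omega=V\cap\Pi_k\ne\emptyset$.
The order of $\Omega$ is the restriction of that of $\Pi_k$. A
\emph{lattice} in $\Omega$ is a maximal separated subset; the sets
$[\xi_j]_2$ then cover $\Omega$. Take a smooth $\chi\ge0$ which equals
$1$ on $[I]_2$ and is supported in $[I]_4$, and divide the functions
$\chi(\xi_j^{-1/2}\xi\xi_j^{-1/2})$ by their sum. This gives a partition
of unity $\{\phi_j\}$ on $\Omega$, with $\phi_j$ supported in $[\xi_j]_4$
and $\|\phi_j\|_{(L)}\le C_L$.

\subsection{Schur complements}

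Let $\xi^{(i)}$ denote the upper left block of $\xi$ of order $i$. For
$\xi\in\Sym(k)$ with $\xi^{(k-1)}>0$ we write
\[
\xi=\begin{pmatrix}A&b\\ b^T&c\end{pmatrix},\qquad
h=b^TA^{-1}b,\qquad s=s_k(\xi)=c-h .
\]
With $w=(w',w_k)$ we have
\begin{equation}\label{schur}
\xi[w]=A[w'+w_kA^{-1}b]+s|w_k|^2 .
\end{equation}
On $\Pi_k$, the function $s_i(\xi):=s_i(\xi^{(i)})$ is thus the minimum
of $\xi^{(i)}[w]$ under the constraint $w_i=1$. It is increasing and
homogeneous of degree one. Hence $s_i(\eta)/s_i(\xi)$ lies between
$\kappa^{-1}$ and $\kappa$ when $\eta\in[\xi]_\kappa$.

\begin{lemma}\label{slope}
Let $A_0\in\Pi_{k-1}$ and $\delta>0$. On the set
$\mathcal R=\{\xi: A\in[A_0]_\kappa,\ \delta/\kappa\le s\le\kappa\delta\}$
define $\theta(\xi)=\delta^{-1/2}A_0^{1/2}A^{-1}b\in\R^{k-1}$. Then, with
constants depending only on $k$ and $\kappa$:
\begin{enumerate}
\item $\xi[w]\sim|A_0^{1/2}w'+\delta^{1/2}w_k\theta(\xi)|^2+\delta|w_k|^2$
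for $\xi\in\mathcal R$;
\item for $\xi,\eta\in\mathcal R$, the least $K$ with $\eta\in[\xi]_K$ is
comparable to $1+|\theta(\xi)-\theta(\eta)|^2$;
\item a separated family in $\mathcal R$ has at most $C\rho^C$ points for
which $\theta$ lies in a given ball of radius $\rho\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from \eqref{schur}. It gives the upper bound in part 2 by
the triangle inequality. It gives the lower bound on choosing
$\delta^{1/2}w_k=1$ and $A_0^{1/2}w'=-\theta(\xi)$. Part 3 follows from
part 2 and \eqref{count}.
\end{proof}

\section{Plurisuperharmonic weights}

In this section and the next, $S=\Sym(N)$, with inner product
$\tr(x\xi)$.

\subsection{A quaternionic Hessian on $S\times\C^N$}

Let $\nabla_{jl}=\nabla_{lj}$ be the derivative on $S$ along
$\frac12(E_{jl}+E_{lj})$, where $E_{jl}$ are the matrix units. It
multiplies $e^{i\tr(x\xi)}$ by $i\xi_{jl}$. On $S\times\C^N$, with
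coordinates $(x,w)$, consider the divergence free vector fields
\[
\partial_j=\frac{\partial}{\partial w_j},\qquad T_j=\sum_l w_l\nabla_{jl}
\]
and their conjugates. The only non-zero commutators among them are
\begin{equation}\label{comm}
[\partial_j,T_l]=[\bar\partial_j,\bar T_l]=\nabla_{jl}.
\end{equation}
For $\zeta=(\alpha,\beta)\in\C^N\times\C^N$ let
$J\zeta=(-\bar\beta,\bar\alpha)$, and define
\[
Z_\zeta=\sum_j(\alpha_j\bar\partial_j+\beta_jT_j),\qquad
L_\zeta=Z_\zeta\overline{Z_\zeta}+Z_{J\zeta}\overline{Z_{J\zeta}} .
\]
By \eqref{comm} and the symmetry of $\nabla_{jl}$, the commutators
$[Z_\zeta,\overline{Z_\zeta}]$ and $[Z_{J\zeta},\overline{Z_{J\zeta}}]$
add up to zero. So $L_\zeta$ is the sum of the squares of four real
vector fields, the real and imaginary parts of $Z_\zeta$ and
$Z_{J\zeta}$. We call a real continuous function $U$
\emph{plurisuperharmonic} if $L_\zeta U\le0$, as a distribution, for all
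$\zeta$. This class is invariant under the maps
$(x,w)\mapsto(t^2OxO^T,tOw)$, for $t>0$ and $O$ orthogonal.

Let $\T$ be the quotient of $S$ by the lattice spanned by an orthonormal
basis. We regard functions on $\T$ as periodic functions on $S$. The aim
of the section is the following result.

\begin{proposition}\label{weight}
Let $\Lambda\ge2$, and let $g\ge0$ be smooth on $\T$, with
$\|g\|_{L^N(\T)}\le1$ and $\|g\|_{C^2}\le\Lambda$. There is a locally
Lipschitz plurisuperharmonic function $U$ on $\T\times\C^N$ such that
\begin{enumerate}
\item $U\ge1$ for $|w|\le1$, and $|U|+|\nabla U|\le\Lambda^C(1+|w|^2)$;
\item $U(\cdot,0)\ge g$ and $\|U(\cdot,0)\|_{L^N(\T)}\le C\log\Lambda$.
\end{enumerate}
The constant $C$ depends only on $N$.
\end{proposition}

To take determinants we use exterior forms, on the model of the flat
quaternionic theory \cite{A,WW}. Let $\omega_j(\zeta)=\alpha_j$ and
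$\omega_j^*(\zeta)=\beta_j$. On functions with values in the exterior
algebra of $(\C^{2N})^*$ define the antiderivations
\[
d_0=\sum_j(\omega_j\wedge\bar\partial_j+\omega_j^*\wedge T_j),\qquad
d_1=\sum_j(\omega_j^*\wedge\partial_j-\omega_j\wedge\bar T_j).
\]
By \eqref{comm}, $d_0^2=d_1^2=0$ and
\[
d_0d_1+d_1d_0=-\sum_{j,l}(\omega_j\wedge\omega_l+
\omega_j^*\wedge\omega_l^*)\nabla_{jl}=0 .
\]
Put $Hu=-d_0d_1u$. This $2$-form is closed for $d_0$ and for $d_1$, and
direct evaluation gives
\[
(Hu)(\zeta,J\zeta)=-L_\zeta u .
\]
A $2$-form $\Theta$ is called \emph{positive} if
$\Theta(\zeta,J\zeta)\ge0$ for all $\zeta$. Since
$\Theta(\zeta,J\zeta')$ is sesquilinear, the values
$\Theta(\zeta,J\zeta)$ determine $\Theta$ by polarization. For a $1$-form
$\omega$ put $\omega^*(\zeta)=-\overline{\omega(J\zeta)}$, which agrees
with the notation $\omega_j^*$. Then
$(\omega\wedge\omega^*)(\zeta,J\zeta)=|\omega(\zeta)|^2+|\omega(J\zeta)|^2$.
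For real $u$ we have $d_1u=(d_0u)^*$, so $d_0u\wedge d_1u$ is positive.
Forms of top degree are identified with scalars by means of
$\omega_1\wedge\omega_1^*\wedge\dots\wedge\omega_N\wedge\omega_N^*$.

\begin{lemma}\label{algebra}
The product of $N$ positive $2$-forms is non-negative. If $\Theta$ is
positive and $\Theta^N\neq0$, then $\Theta(\zeta,J\zeta)>0$ for all
$\zeta\ne0$.
\end{lemma}

\begin{proof}
The Hermitian form $\Theta(\zeta,J\zeta)$ is invariant under $J$, so it
has an orthonormal eigenbasis $\zeta_1,J\zeta_1,\dots,\zeta_N,J\zeta_N$.
Hence $\Theta=\sum_{i=1}^N\lambda_i\,\nu_i\wedge\nu_i^*$, where
$\nu_i=\langle\cdot,\zeta_i\rangle$ and $\lambda_i\ge0$ are the
eigenvalues. This gives the second assertion. For arbitrary $1$-forms
$\nu_i$, the product
$\nu_1\wedge\nu_1^*\wedge\dots\wedge\nu_N\wedge\nu_N^*$ is the
determinant of a linear map of $\C^{2N}$ commuting with $J$. Such a
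determinant is non-negative, because the non-real eigenvalues come in
conjugate pairs and the real ones have even multiplicity. The first
assertion follows by multilinearity.
\end{proof}

\subsection{The obstacle problem}

Let $u_0=2\Lambda(1-|w|^2)$ and $\eps=\Lambda^{-N-1}$. Take a smooth
concave non-decreasing function $\vartheta$ on $\R$ which is the identity
on $(-\infty,\eps]$, is constant on $[2\eps,\infty)$, and has
$|\vartheta''|\le C/\eps$. Take $\chi\in C_c^\infty(\{|w|<1\})$ with
$0\le\chi\le1=\chi(0)$. The obstacle is
\[
\Psi(x,w)=g(x)\chi(\Lambda w)+\vartheta(u_0(w)).
\]
It satisfies $\Psi\le u_0$, with equality on a neighborhood of
$\{|w|\ge1\}$, and $\Psi\ge0$ for $|w|\le1$.

\begin{lemma}\label{obstacle}
There is a plurisuperharmonic function $u$ on $\T\times\C^N$, with
$\Psi\le u\le u_0$, whose Lipschitz constant on $\{|w|<2\}$ is at most
$\Lambda^C$. The distribution $Hu$ has locally bounded coefficients, and
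\begin{equation}\label{contact}
0\le(Hu)^N\le|(H\Psi)^N|\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
We take an envelope and obtain its regularity by moving it, as Bedford
and Taylor do in \cite{BT}. Translations in $w$ do not preserve our
vector fields, so we first add a variable.

\emph{Step 1: lifting.} On $S\times\C^N\times\C^N$, with coordinates
$(x,w,z)$, replace $T_j$ by $T_j+\partial/\partial z_j$. The relations
\eqref{comm} persist, so the new operators $\widetilde L_\zeta$ are again
sums of four squares. A real continuous $F$ with
$\widetilde L_\zeta F\le0$ for all $\zeta$ will be called a
supersolution. For functions independent of $z$ this means
plurisuperharmonic. The lifted vector fields are preserved by the affine
maps
\[
\sigma_{y,a,a'}(x,w,z)=\big(x+y+\re(az^T+za^T),\,w+a,\,z+a'\big),
\qquad y\in S,\ a,a'\in\C^N.
\]
For fixed $(x,w,z)$, the image is an invertible affine function of
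$(y,a,a')$. Averaging $F\circ\sigma_{y,a,a'}$ against an approximate
identity therefore approximates any supersolution, locally uniformly, by
smooth ones. A smooth concave non-decreasing function of two smooth
supersolutions is a supersolution, by the chain rule. So the minimum of
two supersolutions is one too. Finally,
$\widetilde L_\zeta|w|^2=\widetilde L_\zeta|z|^2=|\zeta|^2$. Hence $u_0$
and
\[
G=6+|z|^2-|w|^2
\]
are supersolutions.

\emph{Step 2: the envelope.} Let $\cF$ be the family of supersolutions
$F$ on the whole space with $\Psi\le F\le u_0$, and let $u=\inf\cF$. The
family contains $u_0$ and is closed under minima. It is invariant under
translations in $z$ and under the periods in $x$, so $u$ is a function on
$\T\times\C^N$. Note that
\begin{equation}\label{least}
u\le F\quad\text{for every supersolution $F\ge\Psi$ on }\{|w|<2\}.
\end{equation}
Indeed $\min(F,u_0)$ equals $u_0$ for $1\le|w|<2$, and so extends to a
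member of $\cF$.

Let $t=|y|+|a|\le1$ and $\sigma_\pm=\sigma_{\pm y,\pm a,0}$. Every point
is the midpoint of its images under $\sigma_\pm$, and is moved by at most
$Ct(1+|z|)$. The $C^2$ norm of $\Psi$ on $\{|w|\le3\}$ is at most
$\Lambda^C$. So for some $K=\Lambda^C$, and every $F\in\cF$, the
supersolutions
\[
F\circ\sigma_++KtG,\qquad
\tfrac12(F\circ\sigma_++F\circ\sigma_-)+Kt^2G
\]
majorize $\Psi$ on $\{|w|<2\}$. Apply \eqref{least}, set $z=0$, and take
the infimum over the directed family $\cF$. For $|w|<2$ we get
\begin{align*}
u(x,w)&\le u(x+y,w+a)+6Kt,\\
u(x,w)&\le\tfrac12\big(u(x+y,w+a)+u(x-y,w-a)\big)+6Kt^2 .
\end{align*}
Thus $u$ is Lipschitz and semiconvex on $\{|w|<2\}$. By Dini's theorem it
is a locally uniform limit of members of $\cF$, so it is
plurisuperharmonic.

\emph{Step 3: the Hessian.} By semiconvexity, $Y^2u$ is a measure locally
bounded from below for every smooth real vector field $Y$. The same then
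holds for $L_\zeta u$, which is also non-positive. So $L_\zeta u$ is a
locally bounded function, and by polarization so is $Hu$. By Alexandrov's
theorem \cite[\S6.4]{EG}, at almost every point $u$ has a second order
Taylor expansion, and $Hu$ can be computed from it.

Let $X_0$ be such a point. If $u(X_0)=\Psi(X_0)$, then $u-\Psi$ has a
minimum at $X_0$. So $H\Psi-Hu$ is positive there, and \eqref{contact}
follows from Lemma \ref{algebra}. If $u(X_0)>\Psi(X_0)$, we claim that
$(Hu)^N=0$ at $X_0$. Otherwise $L_\zeta u(X_0)\le-c|\zeta|^2$ for some
$c>0$. Let $q$ be the Taylor polynomial and
$q_1=q+\gamma(|X-X_0|^2-\rho^2/2)$. Choose $\gamma>0$ small, and then
$\rho>0$ small. In the ball $|X-X_0|<\rho$ the function $q_1$ is
plurisuperharmonic and larger than $\Psi$, and near the sphere it is
larger than $u$. Replacing $u$ by $\min(u,q_1)$ in the ball gives a member
of $\cF$ which is smaller than $u$ at $X_0$. This is a contradiction.
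\end{proof}

\subsection{The proof of Proposition \ref{weight}}

We take $U=1+u$. Only the $L^N$ bound remains to be shown, and for this we
adapt an integration by parts of B\l ocki \cite{Bl}. Let $\eta=\Lambda^{-C}$
be the reciprocal of the Lipschitz bound in Lemma \ref{obstacle}, and let
\[
\varphi(w)=\log\frac{1+\eta^2}{|w|^2+\eta^2}.
\]
For $|w|\le1$ we have $0\le\varphi\le C\log\Lambda$. Since $-\varphi$ is
plurisubharmonic in the usual sense and independent of $x$, the form
$H\varphi$ is positive, and
\begin{equation}\label{FS}
(H\varphi)^N=N!\det(-\bar\partial_j\partial_l\varphi)
=\frac{N!\,\eta^2}{(|w|^2+\eta^2)^{N+1}} .
\end{equation}
All integrals below are over $\T\times\{|w|<1\}$, where $u\ge0$. Put
\[
I_k=\int u^k\,(H\varphi)^k\wedge(Hu)^{N-k},\qquad 1\le k\le N.
\]
We claim that
\begin{equation}\label{parts}
I_k=\int\varphi\,\big(ku^{k-1}Hu-k(k-1)u^{k-2}d_0u\wedge d_1u\big)
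\wedge(H\varphi)^{k-1}\wedge(Hu)^{N-k}.
\end{equation}
Let $\Theta$ be a smooth $(2N-2)$-form, closed for $d_0$ and $d_1$, and let
$v_1,v_2$ be smooth and vanish for $|w|=1$. Integration by parts gives
\[
\int v_1\,Hv_2\wedge\Theta=\int d_0v_1\wedge d_1v_2\wedge\Theta
=\int v_2\,Hv_1\wedge\Theta .
\]
With $v_1=u^k$ and $v_2=\varphi$, this is \eqref{parts} for smooth $u$. In
our case $u-u_0$ has compact support in $\{|w|<1\}$, and we mollify it
twice. Mollification in $x$ commutes with $H$. After it, all the terms of
$Hu$ containing a derivative in $x$ are bounded, hence so are the remaining
terms $\bar\partial_j\partial_lu$. A further mollification in $w$ thus gives
smooth functions which approximate $u$, $\nabla u$ and $Hu$ in every $L^q$,
$q<\infty$. This proves \eqref{parts}.

By Lemma \ref{algebra}, the term with $d_0u\wedge d_1u$ may be discarded. So
$I_k\le C(\log\Lambda)I_{k-1}$ for $k\ge2$, while by \eqref{contact}
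\[
I_1=\int\varphi\,(Hu)^N\le\int\varphi\,|(H\Psi)^N| .
\]
The form $H\Psi$ lives on two regions. On $\{|w|\le1/\Lambda\}$, which has
volume $C\Lambda^{-2N}$, we have $|H\Psi|\le C\Lambda^2(1+g)$. This region
contributes at most $C\log\Lambda\int_\T(1+g)^N\le C\log\Lambda$. The shell
$\{0\le u_0\le2\eps\}$ has volume at most $C\eps$, and $\varphi\le C\eps$ on
it. There $H\Psi=\vartheta'Hu_0-\vartheta''d_0u_0\wedge d_1u_0$. The last
form has square zero, so $|(H\Psi)^N|\le C\eps^{-1}\Lambda^{N+1}$, and the
shell contributes at most $C\eps\Lambda^{N+1}=C$. Hence
$I_N\le C(\log\Lambda)^N$.

Finally, $u(x,0)\le u(x,w)+1$ for $|w|\le\eta$, and the density \eqref{FS}
gives this ball a mass bounded from below. Therefore
$\int_\T u(x,0)^Ndx\le C(1+I_N)$. \qed

\section{Littlewood--Paley inequalities in $L^2(W)$}

Let $R$ be large and $\ell=\log R$. Throughout this section $U$ is a locally
Lipschitz plurisuperharmonic function on $S\times\C^N$ with
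\begin{equation}\label{adm}
U\ge1\ \text{ for }|w|\le R^{10},\qquad |U|+|\nabla U|\le R^{C_0}(1+|w|^2).
\end{equation}
We set $W=U(\cdot,0)$ and $\|f\|_W^2=\int_S|f|^2W$. The notation
$X\lessapprox Y$ means $X\le C\ell^CY$, and $X\approx Y$ means that both
$X\lessapprox Y$ and $Y\lessapprox X$ hold. The constants, and the threshold
for $R$, may depend on $N$, $C_0$ and the parameter $\kappa$ below. A function
on $\Sym(k)$ acts as a multiplier on $S$ through the block $\xi^{(k)}$.

\begin{proposition}\label{LP}
There is $L=L(N,C_0)$ with the following property. Let $1\le k\le N$,
$\kappa\geq1$, and let $\{\xi_j\}$ be a separated family in $\Pi_k$ contained
in $[I]_{\kappa R}$.
\begin{enumerate}
\item[(a)] If $m_j\in C_c^\infty(\Pi_k)$ is supported in $[\xi_j]_\kappa$ and
$\|m_j\|_{(L)}\le1$, then
$\sum_j\|m_j(D)f\|_W^2\lessapprox\|f\|_W^2$ for all $f\in L^2(S)$.
\item[(b)] If $f_j\in L^2(S)$ has spectrum in
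$\{\xi:\xi^{(k)}\in[\xi_j]_\kappa\}$, then
$\|\sum_jf_j\|_W^2\lessapprox\sum_j\|f_j\|_W^2$.
\end{enumerate}
\end{proposition}

We prepare the proof with four lemmas.

\subsection{A superharmonic family of Hermitian forms}

Fix $k$, and let $A,b,c,h,s$ refer to $\xi^{(k)}$ as in \S2.3. Write
$x=(x',t)$, where $t=x_{kk}$, and $\xi=(\xi',c)$. Let $\mathcal H$ be the
space of functions $v\in L^2(dx')$ with spectrum in
\[
\Xi=\{\xi': A\in[I]_{R^2},\ |b|\le R^3\}.
\]
We embed $\C^k$ in $\C^N$ by adding zeros. For $w=(w',w_k)\in\C^k$ let
$G_w(\xi')=\exp(-A[w'+w_kA^{-1}b])$. For $v\in\mathcal H$ and $y\ge0$ define
\begin{align*}
M(t,w_k)&=\int_{\C^{k-1}}\int U(x',t,w)\,
\big|G_w(D')e^{ith(D')}v(x')\big|^2\,dx'\,dw',\\
Q(t,y)[v]&=\frac1{2\pi}\int_0^{2\pi}M(t,\sqrt y\,e^{i\alpha})\,d\alpha .
\end{align*}
When $k=1$ there is no $w'$ and no restriction on $\xi'$, and $h=0$, $G_w=1$.

\begin{lemma}\label{super}
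For $v\in\mathcal H$ of norm one, the function
$(t,\tau)\mapsto Q(t,|\tau|)[v]$ is continuous and superharmonic on
$\R\times\C=\R^3$. It satisfies $|Q(t,y)[v]|\le R^C(1+y)$ for all $y$, and
\[
Q(t,y)[v]\ge R^{-C}\quad(y\le R^6),\qquad
|Q(t,y)[v]-Q(t,0)[v]|\le R^C\sqrt y\quad(y\le1).
\]
\end{lemma}

\begin{proof}
On $\Xi$ we have $|A^{-1}b|\le R^5$, and $\int G_w^2\,dw'$ is a constant
multiple of $(\det A)^{-1}$. Moreover
\begin{equation}\label{tail}
G_w\le e^{-|w|^2/(4R^2)}\qquad\text{if }|w_k|\le R^3\text{ and }|w|\ge R^{10}.
\end{equation}
The three bounds follow from these facts, \eqref{adm} and Plancherel's
theorem in $x'$; for the last one we differentiate $U$ and $G_w$ in $w_k$.
Continuity follows from dominated convergence.

For superharmonicity we may assume, by approximation, that $\widehat v$ is
smooth and compactly supported in $\{A>0\}$. For $j,l\le k$ put
\[
P_j=\bar\partial_j-iT_j,\qquad P'_j=\partial_j-i\bar T_j,\qquad
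L_{jl}=P_j\overline{P_l}+\overline{P'_l}P'_j .
\]
If $\zeta=(\alpha,-i\alpha)$ with $\alpha\in\C^k$, then
$L_\zeta=\sum\alpha_j\bar\alpha_lL_{jl}$. These operators do not
differentiate in $w_{k+1},\dots,w_N$, and $U$ is continuous. So
$(L_{jl}U)$ is a negative semidefinite matrix of measures on $S\times\C^k$.

Let $\xi^\flat$ be the matrix $\xi^{(k)}$ with $c$ replaced by $h$. Then
$G_w=e^{-\xi^\flat[w]}$, and $\xi^\flat\nu=0$ for $\nu=(-A^{-1}b,1)$. Define
\[
F_j(x,w)=\nu_j(D')G_w(D')e^{ith(D')}v(x'),\qquad 1\le j\le k .
\]
On a single Fourier mode, $\bar\partial_j$ and $iT_j$ both act as
multiplication by $-(\xi^\flat w)_j$. Likewise $\partial_j$ and $i\bar T_j$
both act as $-(\xi^\flat\bar w)_j$. Consequently
\[
P_jF_l=P'_jF_l=0,\qquad
\sum_j\overline{P_j}F_j=\sum_j\overline{P'_j}F_j=0 .
\]
For $B_{jl}=\overline{F_j}F_l$ this gives
$\sum_jP_jB_{jl}=\sum_jP'_jB_{jl}=0$ and
$\sum_l\overline{P_l}B_{jl}=\sum_l\overline{P'_l}B_{jl}=0$. Hence
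\[
\sum_{j,l}L_{jl}(B_{jl}U)=\sum_{j,l}B_{jl}\,L_{jl}U\le0 .
\]
The functions $B_{jl}U$ decay rapidly in $(x',w')$, locally uniformly in
$(t,w_k)$. So we may test this inequality against functions of $(t,w_k)$
alone. On such functions $P_j$ and $P'_j$ vanish for $j<k$, while
$P_k=\bar\partial_k-iw_k\partial_t$ and
$P'_k=\partial_k-i\bar w_k\partial_t$. Only the term $j=l=k$ survives. Since
$\nu_k=1$, it gives
\[
(\partial_k\bar\partial_k+|w_k|^2\partial_t^2)M\le0 .
\]
The same holds for the circular mean of $M$. In the coordinate $\tau=w_k^2$
the operator is $|w_k|^2$ times the Laplacian of $\R^3$. This proves
superharmonicity off the line $\tau=0$. A line is polar in $\R^3$, so it is
removable for our continuous function.
\end{proof}

The next lemma says that $Q(\cdot,0)$ is an operator valued $A_1$ weight, up
to a logarithm. Let $\gamma_\rho(t)=\rho^{-1}(1+|t|/\rho)^{-M_0}$, where
$M_0=M_0(N,C_0)$ is large.

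\begin{lemma}\label{A1}
If $R^{-3}\le\rho\le R^3$ and $0\le y,y'\le\rho$, then
\[
\int_\R\gamma_\rho(t-t')\,Q(t',y')[v]\,dt'\le C\ell\,Q(t,y)[v],\qquad
t\in\R,\ v\in\mathcal H .
\]
\end{lemma}

\begin{proof}
Let $q\ge0$ be superharmonic in a ball $B_{8\varrho}\subset\R^3$. Let $\sigma$
be a probability measure on the concentric ball $B_{2\varrho}$ whose Newtonian
potential is at most $K/\varrho$, with $K\ge1$. Then
\[
\int q\,d\sigma\le CK\inf_{B_{2\varrho}}q .
\]
Indeed, by the Riesz decomposition, $q$ is the Green potential of a measure on
$B_{4\varrho}$ plus a non-negative function harmonic in $B_{4\varrho}$. For the
second part use Harnack's inequality. For the first, note that on
$B_{4\varrho}$ the Green function lies between $c/\varrho$ and the Newtonian
kernel.

By the bounds in Lemma \ref{super}, we may increase $y'$ so that
$y'\ge R^{-C}$, at the cost of a factor $2$. For $\rho\le\varrho\le R^5$, let
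$\sigma$ be the uniform measure on the cylinder
$\{|t'-t|\le\varrho,\ |\tau|=y'\}$. Its potential is at most
$C\varrho^{-1}\log(2+\varrho/y')\le C\ell/\varrho$. Therefore
\[
\frac1{2\varrho}\int_{t-\varrho}^{t+\varrho}Q(t',y')[v]\,dt'
\le C\ell\,Q(t,y)[v].
\]
Summing over dyadic $\varrho$ takes care of $|t'-t|\le R^5/2$. The rest of the
integral is at most $CR^{C-2(M_0-1)}Q(t,y)[v]$, again by Lemma \ref{super}.
\end{proof}

\subsection{Functions of the Schur complement}

We first dispose of multipliers carried by a single box.

\begin{lemma}\label{single}
Let $\xi_0\in\Pi_k$ lie in $[I]_{R^2}$. Let $\beta$ be supported in a fixed
ball of $\Sym(k)$, with $\|\beta\|_{C^L}\le1$ and $L$ large. Then the
multiplier $\beta(\xi_0^{-1/2}\xi^{(k)}\xi_0^{-1/2})$ has norm $\lessapprox1$
on $L^2(W)$.
\end{lemma}

\begin{proof}
For $k=1$ we have $Q(t,0)[v]=\int W(x',t)|v|^2dx'$ with $v$ arbitrary. So Lemma
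\ref{A1}, applied to the rotations of $U$, gives
\[
\int\gamma_1(t)\,W(x+t\,aa^T)\,dt\lessapprox W(x),\qquad
a\in\R^N,\ R^{-2}\le|a|^2\le R^2 .
\]
For general $k$, fix unit vectors $u_i\in\R^k$ such that the $u_iu_i^T$ form a
basis of $\Sym(k)$, and put $a_i=\xi_0^{-1/2}u_i$. By Fourier inversion, our
operator is an integral of translations by $\sum t_ia_ia_i^T$, against a
density bounded by $C\prod\gamma_1(t_i)$. Apply the Cauchy--Schwarz inequality,
and then the last estimate once for each $i$.
\end{proof}

Given $\delta_1,\dots,\delta_k\in[R^{-2},R^2]$, put $\Sigma_0=S$ and
\[
\Sigma_i=\{\xi\in S:\ \xi^{(i)}\in[I]_{R^2},\
\delta_l/\kappa\le s_l(\xi)\le\kappa\delta_l\ \text{ for }l\le i\},
\qquad 1\le i\le k.
\]
Let $f^w$ be the function with Fourier transform $e^{-\xi[w]}\widehat f(\xi)$,
and let
\[
E_k(f)=\int_{\C^k}\int_SU(x,w)|f^w(x)|^2\,dx\,dw,\qquad E_0(f)=\|f\|_W^2 .
\]
Write $\delta=\delta_k$. Let $\mu$ be the product of $dw'$ with the uniform
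probability on the circle $\delta|w_k|^2=1$, restricted to $|w|\le R^{10}$.

\begin{lemma}\label{chain}
Let $f\in L^2(S)$, and fix $\chi\in C_c^\infty(\R)$.
\begin{enumerate}
\item If $f$ has spectrum in $\Sigma_{k-1}\cap\{|b|\le R^3\}$, then
\[
\sum_{\sigma\in\Z}\|\chi(\delta^{-1}s(D)-\sigma)f\|_W^2\lessapprox\|f\|_W^2 .
\]
\item If $f$ has spectrum in $\Sigma_k$, then
$\|f\|_W^2\approx\delta_1\cdots\delta_{k-1}\iint U|f^w|^2\,dx\,d\mu(w)$.
\item If $f$ has spectrum in $\Sigma_k$, then
$\|f\|_W^2\approx\delta_1\cdots\delta_k\,E_k(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 3 is trivial for $k=0$. We assume it for $k-1$ and prove all three parts
for $k$. Put $v(t)=e^{-ith(D')}f(\cdot,t)\in\mathcal H$ and
\[
\cN_y(f)=\int_\R Q(t,y)[v(t)]\,dt .
\]
By \eqref{schur}, $\cN_y(e^{-ys(D)}f)$ is the mean of $\iint U|f^w|^2dx\,dw'$
over $|w_k|^2=y$. Together with the induction hypothesis, this gives
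\begin{equation}\label{ident}
\cN_0(f)=E_{k-1}(f)\approx\frac{\|f\|_W^2}{\delta_1\cdots\delta_{k-1}},\qquad
E_k(f)=\pi\int_0^\infty\cN_y(e^{-ys(D)}f)\,dy .
\end{equation}
The first relation holds for $f$ as in part 1, and the second for spectrum in
$\Sigma_k$.

A multiplier $\widehat K(s(D))$, with $K$ a kernel on $\R$, acts on $v$ as
convolution with $K$ in $t$. We claim that if $|K|\le C\gamma_\rho$, with
$\rho,y,y'$ as in Lemma \ref{A1}, then
\begin{equation}\label{conv}
\sum_{\sigma\in\Z}\cN_{y'}\big(\widehat K(s(D)-\sigma/\rho)f\big)
\lessapprox\cN_y(f).
\end{equation}
The proof is C\'ordoba's argument for equal intervals \cite{Co}. Let $Q$ be any
bounded positive form on $\mathcal H$. Parseval's identity with period
$2\pi\rho$, followed by the Cauchy--Schwarz inequality, gives
\begin{align*}
\sum_\sigma Q\Big[\int K(u)e^{i\sigma u/\rho}v(t-u)\,du\Big]
&=2\pi\rho\int_0^{2\pi\rho}
Q\Big[\sum_{u'\in u+2\pi\rho\Z}K(u')v(t-u')\Big]du\\
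&\le C\int\gamma_\rho(t-t')\,Q[v(t')]\,dt' .
\end{align*}
Take $Q=Q(t,y')$, integrate in $t$, and apply Lemma \ref{A1} to each vector
$v(t')$. This proves \eqref{conv}. With $y=y'=0$ and $\rho=1/\delta$, it gives
part 1.

Now let $f$ have spectrum in $\Sigma_k$, and take
$\chi_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/\kappa,\kappa]$. The kernel
of $e^{-ys}\chi_1(s/\delta)$ is bounded by $C\gamma_{1/\delta}$ for all
$y\ge-1/\delta$. Keeping only the term $\sigma=0$ in \eqref{conv}, and using
both signs of $y$, we obtain
\[
\cN_y(e^{-ys(D)}f)\approx\cN_0(f),\qquad0\le y\le1/\delta .
\]
At $y=1/\delta$ this is part 2, since by \eqref{tail} the region $|w|>R^{10}$
contributes $O(e^{-R})\|f\|_2^2$, and $\|f\|_2\le\|f\|_W$.

The upper bound persists for $y\le\ell^2/\delta$, because
$\gamma_{1/\delta}\le\ell^2\gamma_{\ell^2/\delta}$. For larger $y$, Lemma
\ref{super} gives
$|\cN_y(e^{-ys(D)}f)|\le R^C(1+y)e^{-2y\delta/\kappa}\|f\|_2^2$. The integral of
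this over $y\ge\ell^2/\delta$ is $O(R^{-m})\|f\|_2^2$ for every $m$. So
\eqref{ident} yields $E_k(f)\approx\delta^{-1}\cN_0(f)$, which is part 3.
\end{proof}

\subsection{The proof of Proposition \ref{LP}}

We argue by induction on $k$, for all $\kappa$ together. For $k=0$ we regard
$\Pi_0$ as a point, and both statements are trivial.

Let $\{A_i\}$ be a lattice in $\Pi_{k-1}$ with partition of unity $\{\phi_i\}$.
For $\delta$ a power of $2$ put
\[
J(i,\delta)=\{j:\ \xi_j^{(k-1)}\in[A_i]_{4\kappa},\
\delta\le s(\xi_j)<2\delta\}.
\]
Each $j$ lies in at least one and at most $C$ of these sets. Only $O(\ell)$
values of $\delta$ occur, and only points $A_i\in[I]_{4\kappa^2R}$. For
$j\in J(i,\delta)$, Lemmas \ref{slope} and \ref{chain} apply on
$[\xi_j]_\kappa$, with $A_0=A_i$, $\delta_l=s_l(A_i)$ for $l<k$, and a larger
constant in place of $\kappa$.

\emph{Proof of (b).} Assign each $j$ to one of its sets. By the induction
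hypothesis in $i$ and the Cauchy--Schwarz inequality in $\delta$, we may assume
that all $j$ lie in a single $J(i,\delta)$. Fix $w$ in the support of $\mu$. If
$\xi_j[w]\le\kappa\ell^2$, then by Lemma \ref{slope} the point $\theta(\xi_j)$
lies in a ball of radius $C\ell$ determined by $w$. This happens for at most
$C\ell^C$ indices. For the other indices, which number at most $R^C$, we have
$\|f_j^w\|_2\le e^{-\ell^2}\|f_j\|_2$. Since $1\le U(\cdot,w)\le R^C$,
\[
\int U\Big|\sum_jf_j^w\Big|^2dx\lessapprox
\sum_j\int U|f_j^w|^2dx+R^Ce^{-2\ell^2}\sum_j\|f_j\|_2^2 .
\]
Integrate with respect to $\mu$, whose mass is at most $R^C$. Then apply part 2
of Lemma \ref{chain} to $\sum f_j$ and to each $f_j$. This gives (b).

\emph{Proof of (a).} Let $\beta\in C_c^\infty(\Sym(k))$ equal $1$ near the
origin, and let $g_i$ be the image of $f$ under the multiplier
$\phi_i(A)\beta(\xi^{(k)}/R^2)$. Then $m_j(D)f=\sum_im_j(D)g_i$, and a term is
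non-zero only if $j\in J(i,\delta)$ for some $\delta$. By Lemma \ref{single} and
the induction hypothesis, $\sum\|g_i\|_W^2\lessapprox\|f\|_W^2$. So it suffices
to show that
\begin{equation}\label{group}
\sum_{j\in J(i,\delta)}\|m_j(D)g_i\|_W^2\lessapprox\|g_i\|_W^2 .
\end{equation}
Let $b_0=0$, and let $b_1,\dots,b_{k-1}$ be the columns of
$\delta^{1/2}A_i^{1/2}$. Define the translated Schur complements
$s^{l}=c-(b+b_l)^TA^{-1}(b+b_l)$. Then $s^0=s$, and on the spectrum of $g_i$
\begin{equation}\label{shift}
\delta^{-1}s^{l}=\delta^{-1}s-2\theta_l(\xi)+O(1),\qquad 1\le l\le k-1 .
\end{equation}
A translation in $b$ is a modulation in $x$, hence an isometry of $L^2(W)$. So
part 1 of Lemma \ref{chain} holds for each $s^l$ on this spectrum. Choose $\chi$
with $\sum_{\sigma\in\Z}\chi(\cdot-\sigma)=1$, and put
\[
g_{i,\sigma}=\prod_{l=0}^{k-1}\chi(\delta^{-1}s^{l}(D)-\sigma_l)\,g_i,
\qquad\sigma\in\Z^k .
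\]
Then $g_i=\sum_\sigma g_{i,\sigma}$, and $k$ applications of the lemma give
$\sum_\sigma\|g_{i,\sigma}\|_W^2\lessapprox\|g_i\|_W^2$.

Suppose that $m_j(D)g_{i,\sigma}\ne0$ and $j\in J(i,\delta)$. By \eqref{shift}
and Lemma \ref{slope}, $\sigma_0=O(1)$ and $\sigma_l=-2\theta_l(\xi_j)+O(1)$
for $l\ge1$. So each $j$ is related to boundedly many $\sigma$, and each
$\sigma$ to boundedly many $j$. Each $m_j(D)$ has norm $\lessapprox1$ on
$L^2(W)$, by Lemma \ref{single}. This proves \eqref{group}. \qed

\section{Multipliers and the Cauchy--Szeg\H{o} projector}

We now combine the two previous sections. The negative assertions are all
proved in \S\ref{nec}.

\subsection{The proof of Theorem \ref{thM}}

By duality and interpolation we may take $p=2N/(N-1)$. We may also assume that
$R$ is large and $\|m\|_{(L)}=1$.

Suppose first that $\Omega=\Pi_N$. By a linear change of variables, $\xi_0=I$.
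Let $U$ satisfy \eqref{adm}, and let $\{\phi_j\}$ be the partition of unity of
a lattice in $\Pi_N$. Proposition \ref{LP} with $k=N$ gives
\begin{equation}\label{weighted}
\|m(D)f\|_W^2\lessapprox\sum_j\|(m\phi_j)(D)f\|_W^2\lessapprox\|f\|_W^2 .
\end{equation}
Let $T=m(D/R^{20})$. The function $m$ is supported in $|\xi|\le CR$, and its
derivatives of order $l\le L$ are $O(R^l)$. So, for $L$ large, the part of the
kernel of $T$ in $|x|\ge1/10$ has $L^1$ norm at most $1/R$. It therefore
suffices to bound $F=Tf$ when $f$ is supported in a ball $B$ of radius $1/10$.
Normalize so that $\|F\|_p=1$. We may assume $\|f\|_p\le1$, and then
$\int_{2B}|F|^p\ge1/2$. By Bernstein's inequality, $\|F\|_{C^2}\le R^C$.

Take a smooth $\chi$ with $\one_{2B}\le\chi\le\one_{3B}$, and let $g$ be the
periodization of $c\chi(1+|F|^2)^{1/(N-1)}$. For a small constant $c$,
Proposition \ref{weight} applies with $\Lambda=R^C$. Call $U_1$ the resulting
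function, and $W_1=U_1(\cdot,0)$. Then $U(x,w)=U_1(x/R^{20},w/R^{10})$ satisfies
\eqref{adm}, with $C_0$ depending only on $N$. Rescaling \eqref{weighted}, and
using $(p/2)'=N$, we obtain
\[
\frac c2\le\int|F|^2W_1\lessapprox\int_B|f|^2W_1
\le\|f\|_p^2\,\|W_1\|_{L^N(\T)}\lessapprox\|f\|_p^2 .
\]
This proves the theorem for $\Pi_N$.

In the general case, identify $V$ with $\cA(V)\subset S$. Take a lattice
$\{\xi_j\}$ in $\Omega$, with partition of unity $\{\phi_j\}$. Let $\pi_j$ be
the projection of $S$ onto $V$ which is orthogonal for the inner product
$\tr(\xi_j^{-1}\eta\xi_j^{-1}\eta')$. The associated norm is uniformly
comparable to $|\cdot|_{\xi_j}$. Let $\chi\in C_c^\infty(\Pi_N)$ equal $1$ on
$[I]_4$ and be supported in $[I]_8$. The function
\[
\widetilde m(\xi)=\sum_j(m\phi_j)(\pi_j\xi)\,
\chi(\xi_j^{-1/2}\xi\xi_j^{-1/2}),\qquad\xi\in S,
\]
extends $m$. It is supported in the order interval $[\xi_0]_{32R}$ of $\Pi_N$,
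and $\|\widetilde m\|_{(L)}\le C$ by \eqref{count}. By de Leeuw's theorem
\cite{dL}, restricting a continuous multiplier to a subspace does not increase
its $M_p$ norm. \qed

\subsection{The proofs of Theorems \ref{thSF} and \ref{thCM}}\label{proofs}

From now on $\Omega$ is symmetric. By Lemma \ref{section}, Theorem \ref{thM}
applies to it for $p_\Omega'\le p\le p_\Omega$.

For any choice of signs, $\sum_{j\in J_\rho}\pm\widehat\psi_j$ is supported in
$[\be]_{e^{\rho+2}}$ and has norm $\|\cdot\|_{(L)}\le C$. So \eqref{dir} follows
from Theorem \ref{thM} and Khintchine's inequality.

Next, for any exponent $1<p<\infty$, inequality \eqref{dir} for $(p',\rho+4)$
implies \eqref{rev} for $(p,\rho)$. Indeed, its dual form bounds
$\|\sum\psi_i*F_i\|_p$ by $\|(\sum|F_i|^2)^{1/2}\|_p$. Let $F_i$ be the sum of
the $f_j$ with $j\in J_\rho$ and $d(\xi_i,\xi_j)<4$. Then
$\sum\psi_i*F_i=\sum f_j$ and $\sum|F_i|^2\le C\sum|f_j|^2$. This proves the
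positive part of Theorem \ref{thSF}.

We turn to the sufficiency of \eqref{index}. Let
$m_z=\Delta^ze^{-\tr\xi}\one_\Omega$. For integers $\rho\ge0$, let $\Phi_\rho$
be the sum of the $\widehat\psi_j$ with $\rho\le d(\xi_j,\be)<\rho+1$. Suppose
that $\re z=\eps>0$, $l\le L$ and $|\eta|_\xi\le1$. By the homogeneity of
$\Delta$, and since $|\tr\eta|\le\tr\xi$,
\[
|\partial_\eta^{\,l}m_z(\xi)|
\le C(1+|z|)^L\prod_{i=1}^r\lambda_i^{\eps}e^{-\lambda_i/2}
\le C_\eps(1+|z|)^Le^{-\eps d(\xi,\be)},
\]
where $\lambda_i$ are the eigenvalues of $\xi$. Applying Theorem \ref{thM} to
each $m_z\Phi_\rho$ and summing, we get
\begin{equation}\label{critical}
\|m_z\|_{M_p}\le C_\eps(1+|z|)^L,\qquad p_\Omega'\le p\le p_\Omega .
\end{equation}
We also recall two facts from \cite[Ch.~VII]{FK} and \cite[\S2.3]{BBGR}. The
kernel of $m_z$ is a constant multiple of
$\Gamma_\Omega(z+\frac nr)\Delta(\be-ix)^{-z-n/r}$, where $\Gamma_\Omega$ is the
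gamma function of the cone; and
\begin{equation}\label{integral}
\int_V|\Delta(\be-ix)|^{-a}\,dx<\infty\quad\Longleftrightarrow\quad a>N .
\end{equation}
Since $n/r=(N+1)/2$, it follows that $\|m_z\|_{M_1}\le C_\eps e^{C|z|}$ on the
line $\re z=\frac{N-1}2+\eps$. Stein's interpolation theorem between this bound
and \eqref{critical}, together with duality, gives $m_\lambda\in M_p$ under
\eqref{index}.

The third function in Theorem \ref{thCM} equals
$e^{2r}m_\lambda(\be-\xi)m_\lambda(\be+\xi)$, so it is in $M_p$ too.

For the second function, call it $m$, we use a theorem of Carbery \cite{Ca} and
Seeger \cite{Se}. Let $\beta\in C_c^\infty(V\setminus\{0\})$ be radial and not
identically zero. The theorem says that if the functions $\beta\,m(t\,\cdot)$,
$t>0$, are bounded in $M_q$ and in some H\"older class, then $m\in M_p$ for
$|\frac1p-\frac12|<|\frac1q-\frac12|$. Our $m$ is homogeneous of degree zero.
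The product $\beta m$ is H\"older continuous, and it equals $m_\lambda$ times a
test function. As \eqref{index} is an open condition, $m\in M_p$. \qed

\subsection{Local bounds for the projector}

Let $p_\Omega'\le p\le p_\Omega$ and $\beta,\chi\in C_c^\infty(V)$. Since
$|\eta|\le C|\xi||\eta|_\xi$, Theorem \ref{thM} gives
$\|\beta\Phi_\rho\|_{M_p}\le C(1+\rho)^C$. The support of $\beta\Phi_\rho$ is
bounded and lies within Euclidean distance $Ce^{-c\rho}$ of $\partial\Omega$. So
the kernel of $(\beta\Phi_\rho)(D/R)$ is bounded by $CR^ne^{-c\rho}$. Use the
first estimate for $\rho\le C\log R$ and the second for larger $\rho$. This
gives
\[
\|\chi\,\cS\,\beta(D/R)\,\chi\|_{L^p\to L^p}\le C(\log R)^C,\qquad R\ge2 .
\]
Let $f\in L^p_\eps$ have compact support, and take $\chi=1$ near that support.
Write $f=\sum f_R$ for the usual dyadic decomposition, and choose $\beta$ so
that $\beta(D/R)f_R=f_R$. We have $\|f_R\|_p\le CR^{-\eps}\|f\|_{L^p_\eps}$, and
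$\|(1-\chi)f_R\|_1=O(R^{-m})\|f\|_p$ for every $m$. Therefore
$\sum_R\|\chi\cS f_R\|_p\le C\|f\|_{L^p_\eps}$. This is the positive part of
Corollary \ref{corS}.

\subsection{Necessary conditions}\label{nec}

Fix a Schwartz function $F$ with $\widehat F=e^{-\tr\xi}$ on $\Omega$.

\emph{The multipliers.} We may take $p\le2$. If $m_\lambda\in M_p$, then
$m_\lambda(D)F=c\,\Delta(2\be-ix)^{-\lambda-n/r}$ is in $L^p$. By
\eqref{integral}, this is \eqref{index}. The other two cases reduce to this one.
First, $m_\lambda$ is the product of the second function with
$(\tr\xi)_+^{r\lambda}e^{-\tr\xi}$, which is in $M_1$. Next, suppose that the
third function is in $M_p$. Localizing it near $-\be$ shows that
$\chi\Delta^\lambda\one_\Omega\in M_p$ for some test function $\chi$ equal to
$1$ near $0$. By dilation, $\chi(\cdot/t)\Delta^\lambda\one_\Omega$ has $M_p$
norm $Ct^{r\lambda}$. A dyadic decomposition of $\widehat F$ then gives
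$m_\lambda=\widehat F\Delta^\lambda\one_\Omega\in M_p$.

\emph{The projector.} Assume the mapping property in Corollary \ref{corS}, and
let $\chi$ be a real test function equal to $1$ on the unit ball. Since
$m_0(D/R)=\cS\widehat F(D/R)$, the operator $\chi\,m_0(D/R)\chi$ has norm
$O(R^\eps)$ on $L^p$, for every $\eps>0$. It is self-adjoint, so we may take
$p\le2$. Testing it on $F(Rx)$ gives
\[
\int_{|x|\le R}|\Delta(2\be-ix)|^{-pn/r}\,dx\le C_\eps R^{p\eps}.
\]
Because $|\Delta(2\be-ix)|\ge|x|$, the integral \eqref{integral} then converges
for every $a>pn/r$. Hence $pn/r\ge N$, that is, $p\ge p_\Omega'$.

\emph{The square functions.} By the implication noted in \S\ref{proofs}, it is
enough to treat \eqref{rev} for $p>p_\Omega$. We use the standard focusing
example on a parabolic slice of $\Omega$. In the notation of Lemma
\ref{section}, formula \eqref{Puc} gives
\[
\cA\big((\be-c)+b+ac\big)[z+tc]=\tfrac12|z+tb|^2+(a-\tfrac12|b|^2)t^2,
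\qquad b,z\in V_{1/2}.
\]
Take $\nu\sim\delta^{-(N-1)/2}$ points $b_j$ in the unit ball of $V_{1/2}$,
separated by a large multiple of $\delta^{1/2}$. Put
$\eta_j=(\be-c)+b_j+(\frac12|b_j|^2+\delta)c$. By the last formula, these points
are at mutual distance greater than $10$, and at distance
$O(\log\frac1\delta)$ from $\be$. For a small constant $\eps$, the box
\[
\{\eta_j+b+ac:\ b\in V_{1/2},\ |b|\le\eps\delta^{1/2},\ |a-(b_j|b)|\le\eps\delta\}
\]
lies in $B_{1/2}(\eta_j)$. Write $x=x_0+z+tc$, and define
\[
f_j(x)=e^{i(\eta_j|x)}\,G_0(x_0)\,G\big(\delta^{1/2}(z+tb_j),\delta t\big).
\]
Here $G$ is a fixed Schwartz function with $G(0)=1$ and spectrum in the ball of
radius $\eps$. The Schwartz function $G_0$ has $\|G_0\|_p=1$, and a spectrum so
small that the spectrum of $f_j$ lies in $B_1(\eta_j)$. These spectra are thus
contained in distinct balls $B_2(\xi_i)$, with $i\in J_\rho$ and
$\rho\le C\log\frac1\delta$.

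For $|z|+|t|$ below a small constant we have $|\sum f_j|\ge\frac12\nu|G_0(x_0)|$.
Counting the $j$ for which $z+tb_j$ lies in a given ball, we also find
\[
\sum_j|f_j(x)|^2\le C\nu\,|G_0(x_0)|^2\big(1+\delta^{1/2}(|z|+|t|)\big)^{-(N-1)} .
\]
Since $p(N-1)/2>N$, the square function has $L^p$ norm at most
$C\nu^{1/2}\delta^{-N/(2p)}$. The best constant in \eqref{rev} is therefore at
least a multiple of $\delta^{\frac N{2p}-\frac{N-1}4}$. The exponent is negative
for $p>p_\Omega$, so the growth in $\rho$ is exponential. This completes the
proofs of Theorems \ref{thSF} and \ref{thCM} and of Corollary \ref{corS}. \qed

\end{document}
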